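\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\CC}{\mathscr C}
\newcommand{\SSS}{\mathscr S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\ut}{\mathbf 1}
\newcommand{\tF}{\widetilde F}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Bimod}{Bimod}
\DeclareMathOperator{\Vect}{Vec}
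\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Realization of rigid C$^*$-tensor categories as whole bimodule categories of factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a small rigid C$^*$-tensor category $\CC$ with simple unit, we construct a II$_1$ factor $M$ whose category of \emph{all} finite index bimodules is equivalent to $\CC$. The ratio between left and right dimensions can be prescribed, and every embedding of $M$ into one of its amplifications comes from $\CC$. For every $\lambda\in(0,1]$ we also construct a $\sigma$-finite III$_\lambda$ factor whose category of all finite index endomorphisms is the product of $\CC$ with the group of modular automorphisms, which is always present.

There is no restriction on the size of the spectrum of $\CC$, and the factors have separable predual when the spectrum is countable. They are obtained from a given realization of $\CC$ by equivariant amalgamated free products with property (T) factors.
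\end{abstract}

\maketitle

\section{Introduction}

The finite index bimodules of a factor $M$ form a rigid C$^*$-tensor category $\Bimod(M)$ with simple unit \cite{LR}. For a II$_1$ factor this category records the outer automorphism group, the fundamental group and the standard invariants of all finite index subfactors. For a $\sigma$-finite factor of type III it is equivalent to the category $\End_0(M)$ of finite index endomorphisms. An abstract category can be realized on a factor in two senses: as a full subcategory of $\Bimod(M)$, or as the whole of $\Bimod(M)$.

Realizations of the first kind always exist. Following the work of Popa \cite{Po93}, they were obtained by Hayashi and Yamagami for amenable categories \cite{HY} and by Yamagami for countable ones \cite{Ya}. The universality of $L(\F_\infty)$ is due to Popa and Shlyakhtenko \cite{PS} and to Brothier, Hartglass and Penneys \cite{BHP}. Giorgetti and Yuan \cite{GY} removed the countability assumption. They realized every category with infinite spectrum $\SSS$ on $L(\F_\SSS)$ and on $\sigma$-finite factors of type III$_\lambda$, $\lambda\in(0,1]$; see \cite{GY2} for bicategories.

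Realizations of the second kind rest on deformation/rigidity theory, and were known for special classes of categories. Building on Ioana, Peterson and Popa \cite{IPP}, Vaes realized the trivial category \cite{Va}, and Falgui\`eres and Vaes realized the representation categories of compact second countable groups \cite{FV}. Deprez and Vaes treated categories arising from Hecke pairs \cite{DV}. The most general result we know of is that of Falgui\`eres and Raum \cite{FR}. It covers the finite categories, the finite-dimensional representations of countable groups, and the finite-dimensional corepresentations of amenable or maximally almost periodic discrete Kac algebras. Popa and Vaes \cite{PV} computed all embeddings $M\to M^t$ for families of factors with prescribed semigroups of symmetries. In type III, Chakraborty \cite{Cha} constructed a III$_1$ factor whose only outer automorphisms are the modular ones; see also \cite{NV}.

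Here we show that realizations of the second kind always exist as well. For every small rigid C$^*$-tensor category $\CC$ with simple unit we construct a II$_1$ factor $M$ with
\[
\Bimod(M)\simeq\CC ,
\]
and, for every $\lambda\in(0,1]$, a $\sigma$-finite III$_\lambda$ factor $M$ with
\[
\End_0(M)\simeq\CC\boxtimes\Vect_{\R/T(M)} ,
\]
where $T(M)$ is Connes' invariant (Theorem \ref{main}). Thus the fully faithful functor of \cite{GY} is replaced by an equivalence, up to the modular automorphisms in type III. To our knowledge this is new already for the Temperley--Lieb--Jones categories at generic index and for the representation categories of $SU_q(n)$, $0<q<1$.

In contrast with \cite{FV,FR}, we need neither a Hopf algebra nor a depth two inclusion behind $\CC$. We start from a realization of the first kind and enlarge the factor until no other bimodule survives. The enlargements are amalgamated free products with one free component for each simple object. They are related to the constructions in \cite{Po93,PS} and to the free products of amplifications in \cite{IPP,PV}. The rigidity comes from \cite{IPP}, combined with Popa's coarse subfactors \cite{Po21}. To handle arbitrary cardinalities we adapt the rigid relations of Vop\v{e}nka, Pultr and Hedrl\'in \cite{VPH}.

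Section \ref{prelim} collects facts on bimodules and property (T). In Section \ref{amalg} we extend an action of $\CC$ to an amalgamated free product (Proposition \ref{extend}) and locate the property (T) subfactors of the latter (Proposition \ref{locate}). In Section \ref{constr} we construct $M$ and determine its bimodules over a large subalgebra (Proposition \ref{rigid}). In Section \ref{realiz} we deal with the modular group and prove the main results (Theorems \ref{extthm} and \ref{main}). Appendix \ref{app} contains the construction of the coarse subfactors.

\section{Preliminaries}\label{prelim}

Throughout, $\CC$ is a small rigid C$^*$-tensor category with simple unit $\ut$, direct sums and subobjects. We fix a set $\SSS\ni\ut$ of representatives of the simple objects, and write $XY$ for the tensor product and $d$ for the intrinsic dimension. An \textbf{action} of $\CC$ on a factor $Q$ is a fully faithful unitary tensor functor $F:\CC\to\Bimod(Q)$. We suppress its unitary tensorators and write $w$ for $F(w)$ when $w$ is an arrow of $\CC$.

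Embeddings are unital and normal, expectations are faithful and normal, and ``separable'' means having separable predual. We write $c(N)$ for the continuous core of $N$ with its canonical trace. For a right $N$-module $H$, $\End(H)$ is the commutant of the right action. For $D$-$N$ bimodules, $\Hom_D(H,H')$ is the space of bounded bimodular maps.

\subsection{Bimodules}

\begin{definition}
Let $H$ be a $D$-$N$ bimodule.
\begin{enumerate}
\item If $N$ has a given semifinite trace, $H$ is \textbf{right-finite} if its right $N$-dimension is finite.
\item If $D$ is a II$_1$ factor, $H$ is \textbf{admissible} if there is an expectation $\End(H)\to D$. Equivalently, $D$ lies in the centralizer of a faithful normal state $\omega$ on $\End(H)$.
\item $H$ is \textbf{coarse} if it embeds into a multiple of $L^2(D)\otimes L^2(N)$.
\end{enumerate}
\end{definition}

Admissibility passes to non-zero sub-bimodules. We use the following standard facts.
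\begin{itemize}
\item[(B1)] Coarseness is preserved by sub-bimodules, direct sums, conjugates, restriction to subalgebras, and Connes fusion with an arbitrary bimodule on either side.
\item[(B2)] A coarse $D$-$D$ bimodule over a II$_1$ factor has no non-zero central vector.
\item[(B3)] If $H$ is admissible, then $x\mapsto x\omega^{1/2}$ maps $\Hom_D(H,H')$ injectively into the $D$-central vectors of $H'\otimes_N\overline H$. Conversely, the partial isometry in the polar decomposition of such a central vector belongs to $\Hom_D(H,H')$.
\end{itemize}

\subsection{Property (T)}

Let $P$ be a II$_1$ factor with property (T) \cite{CJ}. This means that there are a finite set $\Omega\subset P$ and $\varepsilon>0$ such that a $P$-$P$ bimodule has a non-zero central vector as soon as it has a unit vector $\xi$ with $\|x\xi-\xi x\|<\varepsilon$ for $x\in\Omega$. Such a factor is separable.

\begin{lemma}\label{T}
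\begin{enumerate}
\item Let $(N,\Tr)$ be semifinite. Let $(N_\nu)$ be an increasing net of possibly non-unital von Neumann subalgebras, with weakly dense union, on each of which $\Tr$ is semifinite. Every non-zero right-finite $P$-$N$ bimodule contains a non-zero right-finite $P$-$N_\nu$ sub-bimodule for some $\nu$.
\item Let $N=N_1*_{N_0}N_2$ be a separable tracial amalgamated free product. Every non-zero right-finite $P$-$N$ bimodule contains a non-zero right-finite $P$-$N_i$ sub-bimodule for $i=1$ or $i=2$.
\item There is a separable $P$-$P$ bimodule $\cK_0$ without non-zero central vectors such that every right-finite $P$-$P$ bimodule is a direct sum of copies of $L^2(P)$ and of sub-bimodules of $\cK_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After an amplification, the bimodule is $qL^2(N)$ with $\Tr(q)<\infty$ and $P\subset qNq$. Let $p_\nu$ be the unit of $N_\nu$, put $K_\nu=qL^2(N)p_\nu$, and let $E_\nu(x)$ be the trace-preserving expectation of $p_\nu xp_\nu$ onto $N_\nu$. The vector $\xi_\nu=qp_\nu\otimes p_\nu q$ in $K_\nu\otimes_{N_\nu}\overline{K_\nu}=L^2(\End(K_\nu))$ satisfies
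\[
\langle x\xi_\nu y,\xi_\nu\rangle=\Tr(E_\nu(x)E_\nu(y))\longrightarrow\Tr(xy),\qquad x,y\in P .
\]
So for large $\nu$ there is a non-zero central vector. A spectral projection of its absolute value has finite trace and commutes with $P$.

(2) This is \cite[Theorem 4.3]{IPP}, in the form recalled in \cite[Section 2.3]{FR}.

(3) For each $n$, the non-zero, possibly non-unital, $*$-homomorphisms $P\to M_n(P)$ form a separable space for the $\|\cdot\|_2$-distance on $\Omega\cup\{1\}$. If $\theta'$ is close enough to $\theta$, then $\theta(1)\theta'(1)$ is an almost central vector, so $\theta$ and $\theta'$ have a non-zero intertwiner. Take the direct sum of the bimodules given by a countable dense set of homomorphisms, and let $\cK_0$ be the orthogonal complement of the sub-bimodule generated by its central vectors. A non-zero central vector generates a copy of $L^2(P)$, so a maximality argument concludes the proof.
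\end{proof}

\begin{definition}
A factor $N$ is \textbf{$P$-free} if there is no non-zero right-finite $P$-$c(N)$ bimodule.
\end{definition}

If $N$ is a II$_1$ factor, then $c(N)\cong N\otimes L^\infty(\R)$. We may apply Lemma \ref{T}(1) to the tensor products of $N$ with finite-dimensional algebras of step functions. This gives:
\begin{equation}\label{step}
\parbox{0.85\textwidth}{every non-zero right-finite $P$-$c(N)$ bimodule contains a non-zero right-finite $P$-$N$ sub-bimodule.}
\end{equation}
So $N$ is $P$-free exactly when $P$ embeds into no amplification of $N$. By \cite{CJ}, this holds for the factor of any ICC group whose countable subgroups have the Haagerup property.

The next statement is proved in Appendix \ref{app}.

\begin{proposition}\label{coarse}
Let $P$ be a separable II$_1$ factor and $\cL$ a separable $P$-$P$ bimodule without non-zero central vectors. There are hyperfinite II$_1$ subfactors $R_m\subset P$, $m\in\N$, such that:
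\begin{enumerate}
\item $L^2(P)\ominus L^2(R_m)$ is a coarse $R_m$-$R_m$ bimodule;
\item $L^2(P)$ is a coarse $R_m$-$R_{m'}$ bimodule for $m\neq m'$;
\item $\cL$ is a coarse $R_m$-$R_{m'}$ bimodule for all $m,m'$.
\end{enumerate}
\end{proposition}

\section{From actions on factors to actions on amalgamated free products}\label{amalg}

Let $F$ be an action of $\CC$ on a $\sigma$-finite factor $Q$ which contains a II$_1$ subfactor with expectation. For $Y\in\CC$, let $r_Y\in\Hom(\ut,Y\overline Y)$ be part of a standard solution of the conjugate equations, and put
\[
\Psi_Y:\End(F(Y))\to Q,\qquad \Psi_Y(x)=r_Y^*(x\otimes1)r_Y .
\]
Then $d(Y)^{-1}\Psi_Y$ is an expectation onto $Q$. If $Y$ is simple it is the only one.

Let $\alpha,\alpha',\beta\in\SSS$, $w\in\Hom(\beta,\alpha X)$ and $w'\in\Hom(\beta,\alpha'X)$, and let $x:F(\alpha')\to F(\alpha)$ be right $Q$-linear. Moving $w^*$ around the trace, we get
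\begin{equation}\label{ptr}
\Psi_\beta\big(w^*(x\otimes1)w'\big)=\Psi_\alpha(xz),
\end{equation}
where $z\in\Hom(\alpha,\alpha')$ is the partial trace of $w'w^*$ over $X$. Note that $z=0$ if $\alpha\neq\alpha'$, and that $z$ is a scalar otherwise.

Suppose that, for each $j$ in a non-empty set $J$, we are given:
\begin{itemize}
\item a separable finite factor $A_j$, embedded in $Q$, with an expectation $\varepsilon_j:Q\to A_j$;
\item a II$_1$ factor $N_j\supset A_j$ with an expectation $\eta_j:N_j\to A_j$, such that $L^2(N_j)\ominus L^2(A_j)$ is a coarse $A_j$-$A_j$ bimodule.
\end{itemize}
The case $A_j=\C$ is allowed. For $s=(j,\alpha)\in J\times\SSS$, let $A_s\subset N_s$ be a copy of $A_j\subset N_j$, and let $E_s$ be $F(\alpha)$ viewed as an $A_s$-$Q$ bimodule. Put
\[
\cQ=\End\Big(\bigoplus_sE_s\Big),\qquad \cA=\bigoplus_sA_s,\qquad \cN=\bigoplus_sN_s,\qquad \cM=\cQ*_\cA\cN .
\]
Here $\cN\to\cA$ is given by the $\eta_j$, and $\cQ\to\cA$ is $x\mapsto\sum_s d(\alpha)^{-1}\varepsilon_j\Psi_\alpha(p_sxp_s)$, where $p_s$ is the projection onto $E_s$. For amalgamated free products we refer to \cite{Ue} and, without $\sigma$-finiteness, to \cite[Appendix A]{GY}.

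\begin{definition}
Fix $s_0=(j_0,\ut)$ and put $M=p_{s_0}\cM p_{s_0}\supset Q$. We say that $M$ is obtained from $Q$ by \textbf{attaching} the $N_j$ along the $A_j$.
\end{definition}

There is an expectation $E_Q:M\to Q$, so $M$ is $\sigma$-finite. Put $\tF(X)=F(X)\otimes_QL^2(M)$, and $\widetilde E_s=\tF(\alpha)$ for $s=(j,\alpha)$. Since $\cQ$ is a factor,
\[
\cM=\End\Big(\bigoplus_s\widetilde E_s\Big).
\]
Thus each $N_j$ acts on each $\tF(\alpha)$, extending the action of $A_j$. Taking $\alpha=\ut$, we regard $N_j$ as a subfactor of $M$, with expectation. For any right $Q$-module $E$, we write $\EE$ for the expectation $\End(E\otimes_QL^2(M))\to\End(E)$ induced by $E_Q$.

If $\varepsilon_j$ preserves a faithful normal state $\varphi$ on $Q$, then the expectation $M\to N_j$ preserves $\varphi\circ E_Q$, and this state restricts to $\varphi\circ\eta_j$ on $N_j$. If $Q$ is a II$_1$ factor and all $\varepsilon_j,\eta_j$ preserve the traces, then $M$ is tracial.

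The decomposition of $L^2(\cM)$ into reduced words has two consequences. First, $L^2(\cM)\ominus L^2(\cQ)$ is of the form $L^2(\cQ)\otimes_\cA(L^2(\cN)\ominus L^2(\cA))\otimes_\cA\mathcal W$. By (B1),
\begin{equation}\label{dec1}
p_t\big(L^2(\cM)\ominus L^2(\cQ)\big)p_s\ \text{ is a coarse $p_t\cQ p_t$-$p_s\cQ p_s$ bimodule.}
\end{equation}
Second, for some $A_t$-$A_s$ bimodules $\mathcal W_{t,s}$,
\begin{equation}\label{dec2}
\widetilde E_t\otimes_M\overline{\widetilde E_s}=p_tL^2(\cM)p_s\cong\delta_{s,t}L^2(N_s)\oplus\big(L^2(N_t)\otimes_{A_t}\mathcal W_{t,s}\otimes_{A_s}L^2(N_s)\big).
\end{equation}

\begin{lemma}\label{control}
Let $D$ be a II$_1$ factor.
\begin{enumerate}
\item Let $D$ act on $F(\alpha)$ and $F(\beta)$ through two embeddings into $Q$, the first of which has an expectation. Then $\Hom_D(\tF(\alpha),\tF(\beta))=\Hom_D(F(\alpha),F(\beta))\otimes1$.
\item Let $D$ act on $\widetilde E_s$ and $\widetilde E_t$ through embeddings into $N_s$ and $N_t$. Suppose that $L^2(N_s)$ is a coarse $A_s$-$D$ bimodule. Then $\Hom_D(\widetilde E_s,\widetilde E_t)$ is zero if $s\neq t$, and is contained in $N_s$ if $s=t$.
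\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\cM$ be an intertwiner. In case (1), choose the state $\omega$ in (B3) to be $E_\cQ$-invariant. Then $(x-E_\cQ(x))\omega^{1/2}$ is a central vector in the bimodule \eqref{dec1}. In case (2), take $\omega=\tau\circ E_\cN$ on $p_s\cM p_s$. Then $(x-E_\cN(x))\omega^{1/2}$ is a central vector in the second summand of \eqref{dec2}, which is coarse over $D$ by (B1). In both cases the vector vanishes by (B2).
\end{proof}

By (1), applied to a II$_1$ subfactor of $Q$ with expectation, every $Q$-$M$ bimodular map $\tF(\alpha)\to\tF(\beta)$ comes from $\CC$. In particular $Q'\cap M=\C$ and $M$ is a factor.

If $H$ is a left $M$-module, then $\cM$ acts on $\bigoplus_s\widetilde E_s\otimes_MH=\bigoplus_sE_s\otimes_QH$. Since $\cM$ is generated by $\cQ$ and $\cN$, we have the following criterion:
\begin{equation}\label{crit}
\parbox{0.85\textwidth}{a $Q$-linear map $v:H\to H'$ is $M$-linear if and only if $1\otimes v:E_s\otimes_QH\to E_s\otimes_QH'$ is $N_s$-linear for every $s$.}
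\end{equation}

\begin{proposition}\label{extend}
The left action of $Q$ on $\tF(X)$ extends to a left action $\rho_X$ of $M$, in such a way that $\tF$ is an action of $\CC$ on $M$. The subfactor $N_j\subset M$ acts on $\tF(\alpha)$ as $N_{(j,\alpha)}$, and
\begin{equation}\label{square}
\EE\circ\rho_X=\rho_X\circ E_Q .
\end{equation}
\end{proposition}

\begin{proof}
For $Y\in\CC$ and $y\in N_j$, define an operator on $\tF(Y)$ by
\[
\pi_{j,Y}(y)=\sum_{\beta\in\SSS}\sum_w w\,y_{(j,\beta)}\,w^* .
\]
Here $w$ runs over an orthonormal basis of isometries in $\Hom(\beta,Y)$, and $y_s\in N_s$ is the copy of $y$. This is a representation of $N_j$. It extends the action of $A_j$, is independent of the bases, and is natural in $Y$.

Fix $X\neq0$. On $\bigoplus_{(j,\alpha)}\tF(\alpha X)$, let $x\in\cQ$ act as $x\otimes1$ and let $N_{(j,\alpha)}$ act by $\pi_{j,\alpha X}$. These actions agree on $\cA$. Hence they define a $*$-representation $\psi$ of the algebraic amalgamated free product generated by the spaces $p_t\cQ p_s$ and $N_s$.

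The $p_{s_0}$-corner of this algebra is spanned by $Q$ and by words $W=x_0y_1x_1\cdots y_nx_n$ with $n\geq1$. In such a word, each $y_i$ lies in some $N_s$ and each $x_i$ in some $p_t\cQ p_s$, and the letters $y_1,x_1,\dots,x_{n-1},y_n$ have zero expectation onto $\cA$. Expanding, $\psi(W)$ is a finite sum of terms
\[
(x_0\otimes1)w_1\;y_1'z_1y_2'\cdots z_{n-1}y_n'\;w_n^*(x_n\otimes1),\qquad z_i=w_i^*(x_i\otimes1)w_{i+1}\in\cQ ,
\]
where $y_i'$ is a copy of $y_i$ in some $N_{(j_i,\beta_i)}$.

We have $E_\cA(z_i)=0$. This is clear if $(j_i,\beta_i)\neq(j_{i+1},\beta_{i+1})$, and otherwise it follows from \eqref{ptr} and $E_\cA(x_i)=0$. By freeness, $E_\cQ(y_1'z_1\cdots y_n')=0$, and therefore $\EE(\psi(W))=0$. So \eqref{square} holds on the algebraic corner. Composing with $\varphi\circ d(X)^{-1}\Psi_X$, for a faithful normal state $\varphi$ on $Q$, we see that $\psi$ intertwines two faithful normal states. It therefore induces a normal embedding $\rho_X:M\to\End(\tF(X))$ satisfying \eqref{square}.

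By construction, the resulting action of $N_{(j,\alpha)}$ on $\tF(\alpha)\otimes_M\tF(X)=\tF(\alpha X)$ is $\pi_{j,\alpha X}$. By naturality,
\[
\pi_{j,Y}\otimes1=\pi_{j,YX}\quad\text{on }\tF(Y)\otimes_M\tF(X),\qquad Y\in\CC .
\]
Now \eqref{crit} shows that the arrows of $\CC$ act $M$-linearly. It also shows that the canonical unitary $\tF(X)\otimes_M\tF(Y)\to\tF(XY)$ is $M$-linear, because $N_{(j,\alpha)}$ acts on both sides by $\pi_{j,\alpha XY}$. So $\tF$ is a unitary tensor functor, and its values have finite index because $\CC$ is rigid. It is fully faithful by Lemma \ref{control}(1).
\end{proof}

\begin{proposition}\label{locate}
Let $P$ be a II$_1$ factor with property (T), and suppose that $Q$ is $P$-free.
\begin{enumerate}
\item If all $N_j$ are $P$-free, then so is $M$.
\item Every admissible $P$-$M$ bimodule $H$ is spanned by the ranges of the maps in $\Hom_P(K\otimes_{N_s}\widetilde E_s,H)$, where $s\in J\times\SSS$ and $K$ runs over the right-finite $P$-$N_s$ bimodules.
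\end{enumerate}
\end{proposition}

\begin{proof}
The cores $c(\cQ)$ and $c(\cN)$ generate $c(\cM)$, and they are free over $c(\cA)$ for the trace-preserving expectations \cite[Theorem 5.1]{Ue}. Consider the subalgebras
\[
\cQ_1*_{pc(\cA)}\cN_1\subset pc(\cM)p .
\]
Here $p$ is a central projection of $c(\cA)$ of finite trace, supported on finitely many indices $s$, and $\cQ_1\subset pc(\cQ)p$ and $\cN_1\subset pc(\cN)p$ are separable subalgebras containing $pc(\cA)$. These subalgebras form a directed family with dense union.

Let $H'$ be a non-zero right-finite $P$-$c(\cM)$ bimodule. By Lemma \ref{T}(1) and (2), it contains a non-zero right-finite $P$-$\cQ_1$ or $P$-$\cN_1$ sub-bimodule. The right $c(\cQ)$-module, or $c(\cN)$-module, generated by it is again right-finite. The first case is impossible, since $c(\cQ)$ is an amplification of $c(Q)$. By \eqref{step}, we conclude that some $H'p_s$ contains a non-zero right-finite $P$-$N_s$ sub-bimodule. This proves (1).

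For (2), the orthogonal complement of the ranges is again admissible if it is non-zero. So it suffices to find one non-zero map when $H\neq0$. Let $\mathcal B=\End(H\oplus\bigoplus_s\widetilde E_s)$, and let $f\in\mathcal B$ be the projection onto $H$. Choose a faithful normal state $\omega$ on $f\mathcal Bf$ with $P$ in its centralizer. Then $P$ commutes with the copy of $L(\R)$ in $fc(\mathcal B)f$ defined by $\omega$. Take a non-zero projection $q$ of finite trace in that copy. Then $H'=qL^2(c(\mathcal B))(1-f)$ is a non-zero right-finite $P$-$c(\cM)$ bimodule, and we obtain $s$ as above.

Now compute the core of $(f+p_s)\mathcal B(f+p_s)$ with the functional $\omega\oplus(\tau\circ E_\cN)$, whose centralizer contains both $P$ and $N_s$. This shows that, as $P$-$N_s$ bimodules,
\[
H'p_s\subset fL^2(c(\mathcal B))p_s\cong\big(H\otimes_M\overline{\widetilde E_s}\big)\otimes L^2(\R),
\]
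with trivial actions on the last leg. Hence $H\otimes_M\overline{\widetilde E_s}$ contains a non-zero right-finite $P$-$N_s$ sub-bimodule $K$. Since $K\otimes_{N_s}\overline K$ has a non-zero $P$-central vector, so does $H\otimes_M\overline{K\otimes_{N_s}\widetilde E_s}$. Now apply (B3).
\end{proof}

\section{The factor $M$ and its bimodules}\label{constr}

Fix a II$_1$ factor $P$ with property (T), and an action $F_0$ of $\CC$ on a $P$-free II$_1$ factor $Q_0$. We construct factors
\[
Q_0\subset Q_1\subset Q_2\subset Q_3\subset M
\]
by four attachments, extending the action each time by Proposition \ref{extend}. The final action is denoted by $F$. On each of these factors, $\varphi$ denotes the state $\tau\circ E_{Q_0}$ and $\sigma_t$ its modular group. All the expectations $\varepsilon_j$ below are the $\varphi$-preserving ones. They exist by the remarks preceding \eqref{dec1}. Except in the first step, the $\eta_j$ are trace-preserving.

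\subsection{The construction}

\emph{First step.} The type of $M$ is fixed by one of the following sequences $(\gamma_n)_{n\geq1}$:
\begin{itemize}
\item type II$_1$: $\gamma_n=1$ for all $n$;
\item type III$_\lambda$, $0<\lambda<1$: $\gamma_1=\lambda$ and $\gamma_n=1$ for $n>1$;
\item type III$_1$: $\gamma_n=\exp(\vartheta^n)$, where $\vartheta=(1-\sqrt5)/2$.
\end{itemize}
Let $\Gamma\subset\R_+^*$ be the group generated by the $\gamma_n$. Let $(R_\circ,\varphi_\circ)$ be the infinite tensor product of copies of $M_2(\C)$ with respect to the states with densities $(1+\gamma_n)^{-1}\mathrm{diag}(1,\gamma_n)$. Since $\sum_n(\log\gamma_n)^2<\infty$, this product state is quasi-equivalent to the product trace. So $R_\circ$ is the hyperfinite II$_1$ factor.

We obtain $Q_1$ by attaching $R_\circ$ along $\C$, with $\eta=\varphi_\circ$. The modular group of the amalgamated free product is trivial on $\cQ$ and equals $\sigma^{\varphi_\circ}$ on each copy of $R_\circ$. So $Q_1$ is the weakly closed span of the spaces
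\[
Q_1^\gamma=\{x\in Q_1:\sigma_t(x)=\gamma^{it}x\text{ for all }t\},\qquad\gamma\in\Gamma .
\]
The centralizer $(Q_1)_\varphi$ contains the irreducible subfactor $Q_0$, so it is a II$_1$ factor.

\emph{Second step.} Choose an infinite cardinal $\kappa$, and let $I$ be the set of ordinals $i\leq\kappa$. We take $\kappa$ large enough that $(Q_1)_\varphi$ is generated by a family $(u_i)_{i\in I}$ of Haar unitaries, and we take $\kappa=\aleph_0$ if $Q_1$ is separable. Let $B$ be the free group factor with free generators $a$, $b$ and $(h_i)_{i\in I}$, and put $B_0=\{a,b\}''$. We obtain $Q_2$ by attaching $B$ along $\C$. Then $B$ lies in the centralizer of $\varphi$ and is free from $Q_1$.

\emph{Third step.} For every limit ordinal $\delta\in I$ of countable cofinality, fix a sequence $\delta(0)<\delta(1)<\cdots$ with supremum $\delta$. Define subsets of $I\times I$ by
\[
\mathcal E_0=\{(i,i):i\in I\},\qquad \mathcal E_1=\{(i,j):i<j\},\qquad \mathcal E_{n+2}=\{(\delta(n),\delta)\}_\delta\quad(n\geq0).
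\]
Let $\mathcal E$ be their disjoint union. The elements of $\mathcal E_n$ are said to have \emph{label} $n$.

Let $\F_4$ have free generators $g_1,\dots,g_4$, let $S_\infty$ be the group of finitary permutations of $\N$, and put
\[
L=L(S_\infty\wr\F_4)=R\rtimes\F_4,\qquad R=L\Big(\bigoplus_{\F_4}S_\infty\Big),\qquad L_k=R\rtimes\langle g_k\rangle .
\]
The $L_k$ are hyperfinite II$_1$ factors \cite{Co76}. They generate $L$, and $R'\cap L=\C$. The bimodule $L^2(L)\ominus L^2(L(\F_4))$ is coarse over $L(\F_4)$, because $\F_4$ is malnormal in the wreath product. Moreover, $L^2(L)$ is a coarse $L(\F_4)$-$R$ bimodule.

For $e=(i,j)\in\mathcal E$, embed $L(\F_4)$ into the centralizer of $\varphi$ in $Q_2$ by
\[
(g_1,g_2,g_3,g_4)\mapsto\begin{cases}(a,b,h_i,u_i)&\text{if $e$ has label $0$,}\\(a,b,h_i,h_j)&\text{otherwise.}\end{cases}
\]
We obtain $Q_3$ by attaching one copy of $L$ along each of these embeddings. We write $\pi_e:L\to Q_3$ for the resulting embeddings of $L$. The factors $R_\circ$, $B$ and $L$ are $P$-free; for $L$, note that $S_\infty\wr\F_4$ has the Haagerup property \cite{CSV}. By Proposition \ref{locate}(1), $Q_3$ is $P$-free.

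\emph{Fourth step.} We add one more index $e=\circ$, which is the only one with label $\circ$. For this index, the symbols $L$, $L_k$ and $R$ all stand for $R_\circ$, and $\pi_\circ$ is the inclusion $R_\circ\subset Q_3$.

Let $\cK_0$ be as in Lemma \ref{T}(3), and put $\cK=L^2(P)\oplus\cK_0$. Write the separable bimodule $\cK\otimes_P\overline\cK$ as a multiple of $L^2(P)$ plus a bimodule $\cL$ without non-zero central vectors. Note that $\cL\supset\cK_0$. Let $R_m\subset P$ be given by Proposition \ref{coarse}.

Choose distinct integers $m(n,k)$ and isomorphisms $\iota_{n,k}:L_k\to R_{m(n,k)}$, for all labels $n$ and $1\leq k\leq4$. For every $e$ of label $n$ and every $k$, attach a copy of $P$ along $\pi_e(L_k)$, identified with $R_{m(n,k)}$ through $\iota_{n,k}$. This gives $M$, together with embeddings
\[
\pi_{e,k}:P\to M,\qquad \pi_{e,k}\circ\iota_{n,k}=\pi_e|_{L_k}.
\]

If $Q_0$ is separable and $\SSS$ is countable, then $M$ is separable. If all $\gamma_n=1$, then $M$ is a II$_1$ factor.

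\begin{lemma}\label{irr}
\begin{enumerate}
\item The $F(\alpha)$, $\alpha\in\SSS$, are irreducible and pairwise inequivalent as $Q_0$-$M$ bimodules, and also as $B_0$-$M$ bimodules.
\item Fix a label $n$, and let $R$ act on $F(\alpha)$ through $\pi_e$, with $e$ of label $n$. The resulting $R$-$M$ bimodules are irreducible, and inequivalent for distinct pairs $(e,\alpha)$.
\item Let $\theta$ be an automorphism of $R_\circ$. Suppose that $w:F(\alpha)\to F(\alpha')$ is non-zero and right $M$-linear, and that $xw=w\theta(x)$ for $x\in R_\circ$. Then $\theta$ is inner.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Q_0$, apply Lemma \ref{control}(1) four times. Each of $R_\circ$, $B_0$ and $\pi_e(R)$ is contained in a factor attached at one of the first three steps. Apply Lemma \ref{control}(1) at the later steps and Lemma \ref{control}(2) at that step. This shows that intertwiners vanish for distinct indices, and otherwise lie in $R_\circ$, $B$ or $L$ respectively. Since $R_\circ$ is a factor and $B_0'\cap B=R'\cap L=\C$, all the claims follow.
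\end{proof}

\subsection{Bimodules}

We call an $M$-$M$ bimodule \textbf{finite} if it is right-finite, in the case where all $\gamma_n=1$, and if it has finite index, in the other cases. Finite bimodules are admissible over every II$_1$ subfactor of $M$ with expectation. They are stable under sub-bimodules and under fusion with finite index bimodules.

Fix a finite bimodule $H$. For $e,e'$ with the same label and $\alpha\in\SSS$, let $W(e,e',\alpha)$ be the space of right $M$-linear maps $v:F(\alpha)\to H$ such that
\[
\pi_e(x)v=v\pi_{e'}(x),\qquad x\in R .
\]
By Lemma \ref{irr}(2), this is a Hilbert space with inner product $v^*v'$. For fixed $e$, maps belonging to distinct pairs $(e',\alpha)$ have orthogonal ranges.

\begin{lemma}\label{local}
For every $e$, the ranges of the maps in the spaces $W(e,e',\alpha)$ span $H$. Every $v\in W(e,e',\alpha)$ satisfies
\[
\pi_{e,k}(y)v=v\pi_{e',k}(y)\quad(y\in P,\ 1\leq k\leq4),\qquad \pi_e(y)v=v\pi_{e'}(y)\quad(y\in L).
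\]
\end{lemma}

\begin{proof}
Let $n$ be the label of $e$, and let $H_k$ be $H$ viewed as a $P$-$M$ bimodule through $\pi_{e,k}$. We use the notation of Section \ref{amalg} for the fourth step. Thus each $N_s$ is $P$, and each $A_s$ is some $R_{m(s)}$. By Proposition \ref{locate}(2) and Lemma \ref{T}(3), $H_k$ is spanned by the ranges of non-zero intertwiners
\[
V:K\otimes_P\widetilde E_s\to H_k ,
\]
where $K$ is $L^2(P)$ or a right-finite sub-bimodule of $\cK_0$.

We claim that necessarily $K=L^2(P)$ and $m(s)=m(n,k)$. Suppose not. Then $K$ is a coarse $R_{m(n,k)}$-$A_s$ bimodule, by Proposition \ref{coarse}. Take $l\neq k$. There is an intertwiner $V':K'\otimes_P\widetilde E_t\to H_l$, of the same kind, with $V'^*V\neq0$.

Let $R$ act on $K$ through $\iota_{n,k}$ and on $K'$ through $\iota_{n,l}$. Both correspond to the action of $\pi_e(R)$ on $H$, so $V'^*V$ is $R$-linear. Its source is admissible, because $\End(\widetilde E_s)$ has an expectation onto $N_s$ and $K$ is right-finite. By (B3) and \eqref{dec2}, there is a non-zero $R$-central vector in
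\[
\delta_{s,t}\big(K'\otimes_P\overline K\big)\oplus\big(K'\otimes_{A_t}\mathcal W_{t,s}\otimes_{A_s}\overline K\big).
\]
The first summand is contained in $\cK\otimes_P\overline\cK$, which is a coarse $R_{m(n,l)}$-$R_{m(n,k)}$ bimodule by Proposition \ref{coarse}(2) and (3). The second summand is coarse over $R$, because $\overline K$ is a coarse $A_s$-$R$ bimodule. This contradicts (B2) and proves the claim.

Hence $s=((e',k),\alpha)$ for some $e'$ of label $n$. For each $k$, let $W_k(e,e',\alpha)\subset W(e,e',\alpha)$ be the closed subspace of maps that intertwine $\pi_{e',k}$ with $\pi_{e,k}$. We have shown that the ranges of the maps in these subspaces span $H$. An element of $W(e,e',\alpha)$ orthogonal to $W_k(e,e',\alpha)$ has range orthogonal to all these ranges, so it is zero. Thus $W_k(e,e',\alpha)=W(e,e',\alpha)$ for every $k$. The last identity follows because the $L_k$ generate $L$.
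\end{proof}

It remains to see that only $e'=e$ occurs. The following is a set-valued version of the argument of \cite{VPH}.

\begin{lemma}\label{ordinal}
Let $S(i)\subset I$ be finite and non-empty for every $i\in I$. Suppose that, whenever $n\geq1$ and $(i,j)\in\mathcal E_n$, the set $\mathcal E_n\cap(S(i)\times S(j))$ projects onto $S(i)$ and onto $S(j)$. Then $S(i)=\{i\}$ for all $i$.
\end{lemma}

\begin{proof}
The condition for $n=1$ shows that $\min S$ and $f=\max S$ are strictly increasing. Since $I$ is well ordered, $\min S(i)\geq i$.

Suppose that $f(i)>i$ for some $i$, and let $\delta=\sup_rf^r(i)\in I$. Then $\delta$ is a limit ordinal of countable cofinality, and $f(j)<\delta$ for all $j<\delta$. Let $\delta'\in S(\delta)$. By hypothesis, $\delta'$ is a limit ordinal of countable cofinality and $\delta'(n)\in S(\delta(n))$ for all $n$. Thus $\delta'(n)<\delta$ for all $n$, and so $\delta'\leq\delta$. It follows that $S(\delta)=\{\delta\}$.

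Using the hypothesis again, we get $S(\delta(n))=\{\delta(n)\}$ for all $n$. Choose $n$ with $i<\delta(n)$. Then $f^r(i)<f^r(\delta(n))=\delta(n)$ for all $r$, contrary to the definition of $\delta$.
\end{proof}

Let $T\subset M$ be generated by the $\pi_{e,k}(P)$ with $e\in\mathcal E$. It contains all $\pi_e(L)$, $e\in\mathcal E$, and hence $B$ and $(Q_1)_\varphi\supset Q_0$. Let $T_\circ\supset R_\circ$ be generated by the $\pi_{\circ,k}(P)$.

\begin{proposition}\label{rigid}
Every finite bimodule $H$ is a direct sum of bimodules $F(\alpha)$ as a $T$-$M$ bimodule, with finite multiplicities. It is also a direct sum of bimodules $F(\alpha)$ as a $T_\circ$-$M$ bimodule.
\end{proposition}

\begin{proof}
The second statement is Lemma \ref{local} for $e=\circ$.

For the first, let $V_\alpha=\Hom_{B_0}(F(\alpha),H)$. By Lemma \ref{irr}(1), it is a Hilbert space. It is finite-dimensional. In the tracial case this follows by comparing right dimensions. In the other cases, a finite index expectation $\End(H)\to M$ maps $B_0'\cap\End(H)$ into $B_0'\cap M=\C$. By the Pimsner--Popa inequality, this algebra is finite-dimensional, and it contains $V_\alpha V_\alpha^*$.

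For $e\in\mathcal E$ we have $\pi_e(g_1)=a$ and $\pi_e(g_2)=b$. Hence Lemma \ref{local} gives
\begin{equation}\label{sum}
V_\alpha=\bigoplus_{e'}W(e,e',\alpha),
\end{equation}
and the ranges of the maps in the spaces $V_\alpha$ span $H$.

Fix $\alpha$ with $V_\alpha\neq0$, and put
\[
V(i,i')=\{v\in V_\alpha:h_iv=vh_{i'}\},\qquad S(i)=\{i':V(i,i')\neq0\}.
\]
If $v\in V(i,i')$ and $v'\in V(i,i'')$, then the scalar $v^*v'$ intertwines $h_{i''}$ with $h_{i'}$. So it vanishes when $i'\neq i''$, and $S(i)$ is finite.

For $e=(i,j)$ and $e'=(i',j')$ with the same label, Lemma \ref{local} gives $W(e,e',\alpha)\subset V(i,i')\cap V(j,j')$. Together with \eqref{sum} and the orthogonality just noted, this shows that the sets $S(i)$ satisfy the hypotheses of Lemma \ref{ordinal}. So $S(i)=\{i\}$ for all $i$, and \eqref{sum} becomes $V_\alpha=W(e,e,\alpha)$ for all $e\in\mathcal E$. By Lemma \ref{local}, every element of $V_\alpha$ is $T$-linear.
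\end{proof}

\begin{lemma}\label{full}
Every $Q_1$-$M$ bimodular map $v:H\to H'$ between finite bimodules is left $M$-linear.
\end{lemma}

\begin{proof}
Such a map is linear over $Q_0$ and over $R_\circ$. Decompose $H$ and $H'$ as in Proposition \ref{rigid}. By Lemma \ref{irr}, the matrix entries of $v$ are scalars in both decompositions. So $v$ is linear over $T$ and over $T_\circ$.

The same applies, for every $\alpha\in\SSS$, to the $Q_1$-$M$ bimodular map
\[
1\otimes v:F(\alpha)\otimes_MH\to F(\alpha)\otimes_MH' .
\]
This map is defined because $F(\alpha)$ is induced from $Q_1$. Thus $1\otimes v$ commutes with $B$, with the $\pi_e(L)$ and with the $\pi_{e,k}(P)$. By Proposition \ref{extend}, these act on $F(\alpha)$ as the copies with index $\alpha$ in the second, third and fourth steps. Applying \eqref{crit} three times, we find that $v$ is linear over $Q_2$, over $Q_3$, and over $M$.
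\end{proof}

\section{Realization as the whole bimodule category}\label{realiz}

We keep the notation of Section \ref{constr}. Write ${}_tH$ for the bimodule $H$ with its left action composed with $\sigma_t$, and put
\[
\Gamma^\perp=\{t\in\R:\gamma^{it}=1\text{ for all }\gamma\in\Gamma\}.
\]
For a group $G$, regarded as discrete, $\Vect_G$ is the category of finite-dimensional $G$-graded Hilbert spaces with trivial associator.

\begin{lemma}\label{modular}
The factor $M$ has the type indicated in the first step, and $T(M)=\Gamma^\perp$. The assignment $(X,t)\mapsto{}_tF(X)$ defines an action of $\CC\boxtimes\Vect_{\R/\Gamma^\perp}$ on $M$.
\end{lemma}

\begin{proof}
The automorphism $\sigma_t$ is trivial on $Q_1$ exactly when $t\in\Gamma^\perp$. In that case it is trivial on $M$, by Lemma \ref{full} applied to the identity map $L^2(M)\to{}_tL^2(M)$. If $\sigma_t$ is inner then it is trivial, because it fixes $Q_0$ and $Q_0'\cap M=\C$. So $T(M)=\Gamma^\perp$.

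The centralizer $M_\varphi\supset Q_0$ is a factor, so Connes' invariant $S(M)$ is the spectrum of $\Delta_\varphi$. This spectrum contains $\Gamma$. If $\Gamma=\lambda^\Z$, it is contained in $\lambda^\Z\cup\{0\}$ by periodicity. In the last case of the first step $\Gamma$ is dense, since $\vartheta$ is irrational. This determines the type.

On $F(X)=F_0(X)\otimes_{Q_0}L^2(M)$, define $U_t^X=1\otimes\Delta_\varphi^{it}$. Let $\alpha\in\SSS$, let $\tau_\alpha$ be the normalized trace of $\End(F_0(\alpha))$, and let $\EE:\End(F(\alpha))\to\End(F_0(\alpha))$ be the expectation induced by $E_{Q_0}$. Then $U^\alpha_t$ implements the modular group of $\tau_\alpha\circ\EE$.

By \eqref{square} for $\overline\alpha$, applied at all four steps, we have $E_{Q_0}\circ\Psi_\alpha=\Psi^0_\alpha\circ\EE$, where $\Psi_\alpha^0$ refers to $F_0$. The unique expectation $d(\alpha)^{-1}\Psi_\alpha^0$ is trace-preserving. Hence
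\[
\varphi\circ d(\alpha)^{-1}\Psi_\alpha=\tau_\alpha\circ\EE .
\]
So this modular group restricts to $\sigma_t$ on $M$. It follows that, for every $X$,
\[
U_t^X(x\xi y)=\sigma_t(x)U_t^X(\xi)\sigma_t(y),\qquad x,y\in M,\ \xi\in F(X).
\]
The unitaries $U_t^X$ are natural in $X$, multiplicative in $X$ and in $t$, and trivial for $t\in\Gamma^\perp$. They therefore give coherent isomorphisms between $F(X)\otimes_M{}_tL^2(M)$ and ${}_tL^2(M)\otimes_MF(X)$, and hence a unitary tensor functor.

Finally, an intertwiner ${}_tF(\alpha)\to{}_{t'}F(\alpha')$ is $Q_0$-linear. By Lemma \ref{irr}(1), if it is non-zero then $\alpha=\alpha'$ and it is a scalar, which forces $\sigma_t=\sigma_{t'}$.
\end{proof}

\begin{lemma}\label{all}
Every finite bimodule $H$ is a direct sum of bimodules ${}_tF(\alpha)$.
\end{lemma}

\begin{proof}
It suffices to find one such sub-bimodule when $H\neq0$. By Proposition \ref{rigid} and Lemma \ref{irr}(1), there is $\alpha$ for which
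\[
V=\Hom_{(Q_1)_\varphi}(F(\alpha),H)
\]
is a non-zero finite-dimensional Hilbert space.

If $Q_1^\gamma\neq0$, then $Q_1^\gamma(Q_1^\gamma)^*$ spans a non-zero ideal in the algebraically simple algebra $(Q_1)_\varphi$. So there are finitely many $x_i\in Q_1^\gamma$ with $\sum_i x_ix_i^*=1$. Taking products and adjoints, we see that such elements exist for all $\gamma\in\Gamma$.

For $v\in V$, put $\gamma\cdot v=\sum_ix_ivx_i^*$. Since $x_i^*Q_1^\gamma\subset(Q_1)_\varphi$, we have
\[
(\gamma\cdot v)x=xv,\qquad x\in Q_1^\gamma .
\]
This identity characterizes $\gamma\cdot v$. It shows that $\gamma\cdot v\in V$, and that we obtain a unitary representation of the abelian group $\Gamma$ on $V$. Take a unit eigenvector $v$, with character $\zeta$. Then
\[
xv=v\theta_\zeta(x),\qquad x\in Q_1,
\]
where $\theta_\zeta$ is the automorphism of $Q_1$ that multiplies $Q_1^\gamma$ by $\zeta(\gamma)$. This automorphism exists because $\varphi$ is almost periodic on $Q_1$ \cite{Co74}.

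We claim that $\zeta(\gamma)=\gamma^{it}$ for some $t\in\R$. This is clear if $\Gamma$ is cyclic, so consider the III$_1$ case. By Proposition \ref{rigid}, there is an $R_\circ$-$M$ bimodular map $v':F(\alpha')\to H$ with $w=v'^*v\neq0$. Then $xw=w\theta_\zeta(x)$ for $x\in R_\circ$. By Lemma \ref{irr}(3), $\theta_\zeta$ is inner on $R_\circ$.

The off-diagonal matrix units of the successive copies of $M_2(\C)$ form a central sequence in $R_\circ$, and $\theta_\zeta$ multiplies the $n$-th one by $\zeta(\gamma_n)^{\pm1}$. Hence $\zeta(\gamma_n)\to1$. Write $\zeta(\gamma_n)=e^{iy_n}$ with $y_n\to0$. Since $\gamma_{n+2}=\gamma_{n+1}\gamma_n$, we have $y_{n+2}=y_{n+1}+y_n$ for large $n$. The solutions of this recursion that tend to zero are the multiples of $\vartheta^n$. So $\zeta(\gamma_n)=\gamma_n^{it}$ for some $t$ and all large $n$. Any two consecutive $\gamma_n$ generate $\Gamma$, and the claim follows.

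Thus $v:{}_tF(\alpha)\to H$ is a $Q_1$-$M$ bimodular isometry. It is left $M$-linear by Lemma \ref{full}.
\end{proof}

Lemmas \ref{modular} and \ref{all} give the following.

\begin{theorem}\label{extthm}
Let $\CC$ act on a II$_1$ factor $Q_0$. Suppose that some II$_1$ factor with property (T) embeds into no amplification of $Q_0$.
\begin{enumerate}
\item The action extends to an equivalence $F:\CC\to\Bimod(M)$, for a II$_1$ factor $M\supset Q_0$. Every right-finite $M$-$M$ bimodule is a direct sum of bimodules $F(\alpha)$.
\item For every $\lambda\in(0,1]$, the action extends to an equivalence $\CC\boxtimes\Vect_{\R/T(M)}\to\Bimod(M)$, for a $\sigma$-finite III$_\lambda$ factor $M\supset Q_0$.
\end{enumerate}
If $Q_0$ is separable and $\SSS$ is countable, then $M$ is separable.
\end{theorem}

\begin{remark}
The hypothesis on $Q_0$ is automatic when $Q_0$ is separable. Indeed, all amplifications of $Q_0$ embed into its tensor product with the hyperfinite II$_1$ factor. By Ozawa's theorem \cite{Oz}, some infinite simple group with property (T) does not embed into the unitary group of this tensor product.
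\end{remark}

A \textbf{character} of $\CC$ is a map $\chi:\SSS\to\R_+^*$ such that $\chi(\beta)=\chi(\alpha)\chi(\alpha')$ whenever $\beta$ is contained in $\alpha\alpha'$. For an action on a II$_1$ factor, it is well known that the right and left dimensions of $F(\alpha)$ are $\chi(\alpha)d(\alpha)$ and $\chi(\alpha)^{-1}d(\alpha)$ for some character $\chi$. We call $\chi$ the \textbf{modulus} of the action.

\begin{theorem}\label{main}
Let $\CC$ be any small rigid C$^*$-tensor category with simple unit.
\begin{enumerate}
\item For every character $\chi$ of $\CC$, there are a II$_1$ factor $M$ and a unitary tensor equivalence $F:\CC\to\Bimod(M)$ with modulus $\chi$. Moreover, the bimodule associated with any embedding $M\to M^t$, $0<t<\infty$, is a direct sum of bimodules $F(\alpha)$, $\alpha\in\SSS$.
\item For every $\lambda\in(0,1]$, there is a $\sigma$-finite III$_\lambda$ factor $M$ with
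\[
\End_0(M)\simeq\CC\boxtimes\Vect_{\R/T(M)}.
\]
Here $T(M)=(2\pi/\log\lambda)\Z$ if $\lambda<1$, and $T(M)=\{0\}$ if $\lambda=1$.
\end{enumerate}
If the spectrum of $\CC$ is countable, these factors can be chosen with separable predual.
\end{theorem}

\begin{proof}
By \cite[Section 5]{GY}, every such category with infinite spectrum $\SSS$ acts on the free group factor $L(\F_\SSS)$. Applying this to $\CC\boxtimes\Vect_\Z$, we get an action $F'$ of $\CC$ on a free group factor $Q'$, which is separable if $\SSS$ is countable. Let $\chi'$ be its modulus.

A trace-scaling flow on the hyperfinite II$_\infty$ factor gives an action $G$ of $\Vect_{\R_+^*}$ on $L(S_\infty)$, in which $G(t)$ has right dimension $t$. The character $\chi/\chi'$ defines a grading of $\CC$ by $\R_+^*$. Therefore
\[
F_0(\alpha)=F'(\alpha)\otimes G\big(\chi(\alpha)/\chi'(\alpha)\big)
\]
defines an action of $\CC$ on $Q_0=Q'\otimes L(S_\infty)$, with modulus $\chi$.

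The factor $Q_0$ is $P$-free for $P=L(SL_3(\Z))$, by the Haagerup property, so Theorem \ref{extthm} applies. In the tracial case, induction from $Q_0$ to $M$ preserves right dimensions, so the modulus is still $\chi$. In type III, we use the equivalence $\End_0(M)\simeq\Bimod(M)$.
\end{proof}

\begin{remark}
By part (1), the pairs $(\CC,\chi)$ that occur as the bimodule category and the modulus of a II$_1$ factor are subject to no restriction. In part (2), the second tensor factor cannot be removed: in every factor, the modular automorphisms give pairwise inequivalent invertible bimodules indexed by $\R/T(M)$.
\end{remark}

The factors constructed here contain subfactors with property (T), so they are far from amenable. They do not answer the question, stated in \cite{GY}, of whether every countably generated category acts on a hyperfinite factor; see \cite{Ki} for recent progress. We have also not treated factors of type III$_0$.

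\appendix

\section{Coarse hyperfinite subfactors}\label{app}

Popa \cite{Po21} proved that every separable II$_1$ factor contains a coarse hyperfinite subfactor. Related constructions for prescribed bimodules appear in \cite[Sections 5 and 6]{FIT}. We follow Popa's inductive scheme and give a proof of the version needed here.

A \emph{Pauli basis} in a factor is the image $s_0=1,s_1,s_2,s_3$ of the Pauli matrices under an embedding of $M_2(\C)$.

\begin{lemma}\label{pauli}
Let $N$ be a II$_1$ factor, $\cZ$ an $N$-$N$ bimodule and $\varepsilon>0$. Let $\Xi,\Xi'\subset\cZ$ be finite sets, with $\Xi$ orthogonal to the central vectors. There is a Pauli basis in $N$ such that
\[
|\langle s_i\xi s_j,\xi'\rangle|<\varepsilon,\qquad\xi\in\Xi,\ \xi'\in\Xi',\ (i,j)\neq(0,0).
\]
\end{lemma}

\begin{proof}
For a subfactor $D\subset N$, let $z_D$ be the projection onto the $D$-central vectors. We first find $D\cong M_r(\C)$, with $r$ an arbitrarily large power of $2$, such that $\|z_D\xi\|$ is as small as we wish for all $\xi\in\Xi$.

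By taking direct sums, it suffices to treat a single vector $\xi\neq0$. The closed convex hull of the vectors $u\xi u^*$, with $u\in N$ unitary, contains $z_N\xi=0$. So some $u$ satisfies $\|u\xi u^*-\xi\|>\|\xi\|$. Approximating its spectral projections, we may assume that $u$ lies in a dyadic matrix subfactor $D$. Then $\|\xi-z_D\xi\|\geq\|\xi\|/2$, and hence $\|z_D\xi\|^2\leq\frac34\|\xi\|^2$. Since $z_{D'\cap N}z_D\xi=z_N\xi=0$, we can iterate inside $D'\cap N$. Enlarging $D$ only decreases $\|z_D\xi\|$.

Now conjugate a Pauli basis of $D$ by a Haar distributed unitary of $D$. For $i,j\neq0$, the mean of $s_i$ is zero. The mean of $s_i\otimes s_j$ is a linear combination of the identity and the flip. Computing traces, we find that the mean of $s_i\xi s_j$ is
\[
\delta_{i,j}\,\frac{r^2z_D\xi-\xi}{r^2-1}.
\]
So all the coefficients in the statement have small mean. As functions on the unitary group of $D$, they are bounded, and their modulus of continuity for $\|\cdot\|_2$ does not depend on $D$. By concentration of measure \cite{GM}, for large $r$ they are simultaneously close to their means with positive probability.
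\end{proof}

\begin{proof}[Proof of Proposition \ref{coarse}]
Put $\cZ=L^2(P)\oplus\cL$, and let $(\xi_k)$ be a dense sequence in its unit ball. We construct mutually commuting Pauli bases in $P$. Let $D_n$ be the algebra generated by the first $n$ of them, and let $G_n$ be its orthonormal basis of $4^n$ products. Let $e_n$ be the projection of $\cZ$ onto $L^2(D_n)$, and put $\xi_{k,n}=(1-e_n)\xi_k$.

The $(D_n'\cap P)$-central vectors of $\cZ$ are spanned by the products of elements of $D_n$ with $P$-central vectors. So they form exactly $L^2(D_n)$. Apply Lemma \ref{pauli} to $D_n'\cap P$, with
\[
\Xi=\{g\xi_{k,n}h:g,h\in G_n,\ k\leq n\},\qquad \Xi'=\{\xi_{k,n}:k\leq n\}\cup\{1\}.
\]
We obtain the next Pauli basis so that, for $k\leq n$,
\[
\|e_{n+1}\xi_{k,n}\|\leq8^{-n},\qquad|\langle g\xi_{k,n}h,\xi_{k,n}\rangle|\leq8^{-n}\quad\text{for }(g,h)\in G_{n+1}^2\setminus G_n^2 .
\]

Let $D$ be the hyperfinite II$_1$ factor generated by the $D_n$, and let $\xi_{k,\infty}$ be the component of $\xi_k$ orthogonal to $L^2(D)$. For $n\geq k$ we have $\|\xi_{k,\infty}-\xi_{k,n}\|\leq2\cdot8^{-n}$. Hence
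\[
|\langle g\xi_{k,\infty}h,\xi_{k,\infty}\rangle|\leq5\cdot8^{-n},\qquad(g,h)\in G_{n+1}^2\setminus G_n^2 .
\]
There are at most $16^{n+1}$ such pairs, so these coefficients are square summable over all pairs $(g,h)$. Thus the positive functional $x\otimes y^{op}\mapsto\langle x\xi_{k,\infty}y,\xi_{k,\infty}\rangle$ has an $L^2$ density with respect to $\tau\otimes\tau$. It is therefore normal on $D\mathbin{\overline\otimes}D^{op}$, and $\xi_{k,\infty}$ generates a coarse bimodule. By density, $\cZ\ominus L^2(D)$ is a coarse $D$-$D$ bimodule.

It remains to find subfactors $R_m\subset D$ that satisfy (1) and (2) with $D$ in place of $P$. Let $\Lambda_0=\Z\wr\Z$, which is amenable, ICC and torsion free. It is malnormal in $\Z\wr\Lambda_0$. Let $\Lambda$ be the kernel of the homomorphism $\Z\wr\Lambda_0\to\Z$ that sums the coordinates. Let $y$ be the generator of one coordinate, and put $\Lambda_m=y^m\Lambda_0y^{-m}\subset\Lambda$.

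If $g\in\Lambda$ and $g\Lambda_mg^{-1}\cap\Lambda_{m'}$ is non-trivial, then $y^{-m'}gy^m\in\Lambda_0$. This forces $m=m'$ and $g\in\Lambda_m$. In particular $\Lambda$ is ICC. It is also amenable, so $D\cong L(\Lambda)$ by \cite{Co76}. Decomposing $\Lambda$ into double cosets, we see that the subfactors $R_m=L(\Lambda_m)$ have the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHP} A. Brothier, M. Hartglass, D. Penneys, \emph{Rigid C$^*$-tensor categories of bimodules over interpolated free group factors}, J. Math. Phys. 53 (2012).

\bibitem{Cha} S. Chakraborty, \emph{A type III$_1$ factor with the smallest outer automorphism group}, arXiv:2312.04702.

\bibitem{Co74} A. Connes, \emph{Almost periodic states and factors of type III$_1$}, J. Funct. Anal. 16 (1974).

\bibitem{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem{CJ} A. Connes, V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. 17 (1985).

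\bibitem{CSV} Y. Cornulier, Y. Stalder, A. Valette, \emph{Proper actions of wreath products and generalizations}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{DV} S. Deprez, S. Vaes, \emph{A classification of all finite index subfactors for a class of group-measure space II$_1$ factors}, arXiv:1002.2129.

\bibitem{FR} S. Falgui\`eres, S. Raum, \emph{Tensor C$^*$-categories arising as bimodule categories of II$_1$ factors}, Adv. Math. 237 (2013), arXiv:1112.4088.

\bibitem{FV} S. Falgui\`eres, S. Vaes, \emph{The representation category of any compact group is the bimodule category of a II$_1$ factor}, J. Reine Angew. Math. 643 (2010).

\bibitem{FIT} A. Fern\'andez Quero, A. Ioana, H. Tan, \emph{A class of II$_1$ factors without non-trivial crossed product decompositions}, arXiv:2606.31929.

\bibitem{GY} L. Giorgetti, W. Yuan, \emph{Realization of rigid C$^*$-tensor categories via Tomita bimodules}, J. Operator Theory 81 (2019), arXiv:1712.09311.

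\bibitem{GY2} L. Giorgetti, W. Yuan, \emph{Realization of rigid C$^*$-bicategories as bimodules over type II$_1$ von Neumann algebras}, Adv. Math. 415 (2023).

\bibitem{GM} M. Gromov, V. Milman, \emph{A topological application of the isoperimetric inequality}, Amer. J. Math. 105 (1983).

\bibitem{HY} T. Hayashi, S. Yamagami, \emph{Amenable tensor categories and their realizations as AFD bimodules}, J. Funct. Anal. 172 (2000).

\bibitem{IPP} A. Ioana, J. Peterson, S. Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. 200 (2008).

\bibitem{Ki} K. Kitamura, \emph{Classifiable C$^*$-algebras have quantum symmetries}, arXiv:2609.16999.

\bibitem{LR} R. Longo, J. E. Roberts, \emph{A theory of dimension}, K-Theory 11 (1997).

\bibitem{NV} S. Novac, S. Vaes, \emph{Outer automorphism groups of III$_1$ factors}, arXiv:2612.03926.

\bibitem{Oz} N. Ozawa, \emph{There is no separable universal II$_1$-factor}, Proc. Amer. Math. Soc. 132 (2004).

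\bibitem{Po93} S. Popa, \emph{Markov traces on universal Jones algebras and subfactors of finite index}, Invent. Math. 111 (1993).

\bibitem{Po21} S. Popa, \emph{Coarse decomposition of II$_1$ factors}, Duke Math. J. 170 (2021).

\bibitem{PS} S. Popa, D. Shlyakhtenko, \emph{Universal properties of $L(\F_\infty)$ in subfactor theory}, Acta Math. 191 (2003).

\bibitem{PV} S. Popa, S. Vaes, \emph{W$^*$-rigidity paradigms for embeddings of II$_1$ factors}, arXiv:2102.01664.

\bibitem{Ue} Y. Ueda, \emph{Amalgamated free product over Cartan subalgebra}, Pacific J. Math. 191 (1999).

\bibitem{Va} S. Vaes, \emph{Factors of type II$_1$ without non-trivial finite index subfactors}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{VPH} P. Vop\v{e}nka, A. Pultr, Z. Hedrl\'in, \emph{A rigid relation exists on any set}, Comment. Math. Univ. Carolinae 6 (1965).

\bibitem{Ya} S. Yamagami, \emph{C$^*$-tensor categories and free product bimodules}, J. Funct. Anal. 197 (2003).

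\end{thebibliography}

\end{document}
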